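\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}{\mathrm{Mod}}
\newcommand{\qc}{\mathrm{QCoh}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\tot}{\operatorname{Tot}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\einf}{\mathbf{E}_\infty}
\newcommand{\gm}{\mathbb{G}_m}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

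\begin{document}

\title[Smooth stable homotopy theories]{Smooth stable homotopy theories, Deligne--Mumford stacks, and Picard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero. We show that a rigid symmetric monoidal stable $\infty$-category which is smooth and proper over $k[u^{\pm1}]$ is the $\infty$-category of sheaves on a unique smooth and proper even periodic Deligne--Mumford stack. No $t$-structure, fiber functor or ample family is assumed. The zero-dimensional case corresponds to Deligne's classification of symmetric fusion categories. As applications, we classify the thick and localizing ideals of such an $\infty$-category and describe its Picard group. We also show that a smooth and proper Calabi--Yau category admits a rigid symmetric monoidal structure only if it is the derived category of a Deligne--Mumford stack.
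\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Even periodic derived stacks}

A \emph{stable homotopy theory} is a presentably symmetric monoidal stable $\infty$-category. It is \emph{rigid} if it is compactly generated and its compact and dualizable objects coincide. One of the main ways to study a stable homotopy theory is to identify it with sheaves on a stack.

For instance, Mathew \cite{torus} descends the stable module category of an abelian $p$-group along a torus action, and arrives at modules over the Tate construction $k^{t\mathbb{T}^n}$. These are the sheaves on an even periodic refinement of $\mathbb{P}^{n-1}$. Dade's theorem \cite{Dade} and the abelian case of the Benson--Iyengar--Krause theorem \cite{BIK} then reflect the geometry of projective space. The Picard group of topological modular forms is computed in the same spirit \cite{MM,MS}.

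In these arguments the stack is known beforehand. This paper asks which stable homotopy theories come from a stack, and constructs the stack from the $\infty$-category alone. From now on $k$ is a field of characteristic zero, and $K$ is the $\einf$-ring $k[u^{\pm1}]$ with $|u|=2$.

\begin{definition}
An \textbf{even periodic Deligne--Mumford stack} over $K$ is a pair $\X=(X,\otop)$. Here $X$ is a Deligne--Mumford stack over $k$, and $\otop$ is an \'etale sheaf of $\einf$-$K$-algebras with natural isomorphisms $\pi_*\otop(\spec S)\simeq S[u^{\pm1}]$ for $\spec S$ \'etale over $X$. We call $\X$ smooth, proper, etc.\ if $X$ is.
\end{definition}

\subsection{The recognition theorem}

We use the usual finiteness conditions of noncommutative geometry (cf.\ \cite{TV}). None of them involves a tensor product.

\begin{definition}
A compactly generated $K$-linear $\infty$-category $\C$ is \textbf{proper} if mapping spectra between compact objects are perfect over $K$. It is \textbf{smooth} if its diagonal bimodule is compact. It is \textbf{of finite type} if it is smooth and the subcategory $\C^\omega$ of compact objects is compact among small, idempotent complete, stable $K$-linear $\infty$-categories.
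\end{definition}

Our main result is the following.

\begin{theorem}\label{mainA}
The construction $\X\mapsto\qc(\X)$ gives a bijection between equivalence classes of
\begin{enumerate}
\item smooth and proper even periodic Deligne--Mumford stacks over $K$, and
\item rigid stable homotopy theories over $K$ which are smooth and proper.
\end{enumerate}
\end{theorem}

Properness can be relaxed. Call $\C$ \emph{Schur-finite} if each compact object is annihilated by some Schur functor. Objects with this property form a thick subcategory (cf.\ \cite{Mazza}), so the condition is automatic if the unit generates $\C$.

\begin{theorem}\label{mainB}
Let $\C$ be a rigid stable homotopy theory over $K$ which is of finite type and Schur-finite. Then there is a smooth, separated, finite type even periodic Deligne--Mumford stack $\X$ and a $K$-linear symmetric monoidal equivalence $\C\simeq\qc(\X)$.
\end{theorem}

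For stable homotopy theories over $k$ rather than $K$, the same holds with a quotient $[X/\gm]$ in place of $X$ (Proposition \ref{graded}). The rational Tate construction $k^{t\mathbb{T}^n}$ is the case $X=\mathbb{A}^n\setminus\{0\}$.

These statements are of Tannakian type. The reconstruction theorems of \cite{Balmer,BHL} recover a space which is given in advance, and the recognition theorems in \cite[Ch.~9]{SAG} require a $t$-structure. Deligne \cite{Deligne} treats abelian tensor categories, and Iwanari \cite{Iwanari} treats stable $\infty$-categories generated by objects which behave like vector bundles. Closest to our setting are Mathew's residue fields for noetherian rational $\einf$-rings \cite{residue}, the geometric points of Barthel--Hyslop--Ramzi \cite{BHR}, and Hyslop's nilpotence theorem for Schur-finite rational rigid 2-rings \cite{Hyslop}. Those works study the points of $\C$. What is new here is that the points assemble into an algebraic stack of finite type, from which $\C$ can be recovered.

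The hypothesis on the characteristic cannot be dropped. In characteristic $5$, the Verlinde category is a symmetric fusion category with an object satisfying $V\otimes V\simeq\one\oplus V$, and no perfect complex on a nonempty stack satisfies this. In particular, we prove nothing new about the modular representations studied in \cite{torus}.

\subsection{Our approach}

One would like to apply Artin's criteria to the moduli problem of symmetric monoidal functors $\C\to\md(B)$. The obstacle is finite presentation. Such a functor involves infinitely many coherence data, and in the periodic setting there is no connectivity to control them.

We therefore discard the coherences and restore them later. Smoothness lets us extend a geometric point of $\C$ over a power series ring. We remember only that this extension is symmetric monoidal \emph{up to homotopy}. This is a finite amount of data, so Artin approximation moves it to an \'etale neighborhood of the origin in affine space. There it defines a commutative algebra in the homotopy category of $\C$ which turns out to be \emph{separable}. By a theorem of Ramzi \cite{Ramzi}, it is then an $\einf$-algebra. The algebras so obtained form an \'etale atlas.

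\subsection{Ideals, Picard groups, and Calabi--Yau categories}

Once $\X$ is available, the two problems considered in \cite{torus} can be treated for every $\C$ as in Theorem \ref{mainB}. The localizing ideals of $\C$ correspond to subsets of $|X|$, and the Balmer spectrum of $\C^\omega$ is $|X|$ (Theorem \ref{ideals}). In the proper case, the Picard group agrees with $\mathbb{Z}/2\times\pic(X)$ up to a kernel and a cokernel controlled by coherent cohomology (Theorem \ref{picard}).

There is also a consequence for ordinary dg categories.

\begin{theorem}\label{mainCY}
Suppose $k$ is algebraically closed. Let $\mathcal{A}$ be a small, idempotent complete, smooth and proper $k$-linear stable $\infty$-category whose Serre functor is equivalent to a shift. The following are equivalent:
\begin{enumerate}
\item $\mathcal{A}$ has a $k$-linear symmetric monoidal structure in which every object is dualizable.
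\item $\mathcal{A}\simeq\mathrm{Perf}(X)$ for an ordinary smooth and proper Deligne--Mumford stack $X$.
\end{enumerate}
\end{theorem}

\section{Points of stable homotopy theories}

\subsection{Generalities}

Let $\C$ be a smooth rigid stable homotopy theory over $K$, and put $\Gamma=\mathrm{Hom}(\one,-)$. For an $\einf$-$K$-algebra $B$, let $\C_B=\C\otimes_K\md(B)$. The functor $\Gamma\colon\C_B\to\md(B)$ commutes with colimits and with base change in $B$. For a discrete $k$-algebra $S$ we write $K_S=K\otimes_kS$, and we abbreviate $\C_{K_S}$ and $\otimes_{K_S}$ to $\C_S$ and $\otimes_S$. Tensor products are derived. If $S$ is regular noetherian of finite dimension, then a $K_S$-module is perfect if and only if its $\pi_0$ and $\pi_1$ are finitely generated.

If $B$ is a filtered colimit of algebras $B_j$, then $\C_B^\omega=\varinjlim\C_{B_j}^\omega$. Thus finitely many compact objects, morphisms between them, and identities up to homotopy descend to some $B_j$. So does the property that such a morphism is an equivalence. We refer to this as \emph{spreading out}.

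By rigidity, $\E\mapsto\Gamma(\E\otimes-)$ identifies $\C_B$ with the cocontinuous $K$-linear functors $F\colon\C\to\md(B)$. We call $\E$ the \emph{kernel} of $F$. It equals $(\mathrm{id}\otimes F)(\Delta)$, where $\Delta\in\C\otimes_K\C$ is the kernel of the identity. Smoothness says that $\Delta$ is compact, and this has two consequences. First, if $F$ preserves compact objects, then its kernel is compact. Second, $\Delta$ lies in the thick subcategory generated by finitely many external products of compact objects, so $\C$ has a single compact generator $G$. We take $G$ to contain $\one$ as a summand.

\begin{lemma}\label{smoothproper}
If $\C$ is smooth and proper, then it is of finite type and Schur-finite.
\end{lemma}
\begin{proof}
The $\infty$-category $\C^\omega$ is dualizable among small $K$-linear $\infty$-categories, hence compact (cf.\ \cite{TV}).

For $Q\in\C^\omega$, let $\ell(Q)$ be the dimension of $\pi_0\oplus\pi_1$ of $\Gamma(G\otimes Q)$. Given $P\in\C^\omega$, choose $c$ such that $G\otimes P\otimes P^\vee$ is a retract of an iterated extension of $c$ shifts of $G$. Then $\ell(P\otimes P^\vee\otimes Q)\leq c\,\ell(Q)$, so $\dim\pi_0\mathrm{End}(P^{\otimes n})\leq c^n\ell(\one)$. For large $n$ this is less than $n!$. Some block of $k[\Sigma_n]$ therefore acts by zero on $P^{\otimes n}$.
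\end{proof}

\begin{definition}
A \textbf{point} $x$ of $\C$ over $B$ is a cocontinuous $K$-linear symmetric monoidal functor $x^*\colon\C\to\md(B)$. It is \textbf{geometric} if $B=K_L$ for an algebraically closed field $L$. A commutative algebra $A$ in $\C$ is \textbf{affine} if $\Gamma$ is conservative on $A$-modules.
\end{definition}

If $A$ is affine, then $\md_\C(A)\simeq\md(\Gamma(A))$ by \cite[Prop.~7.1.2.7]{HA}, so $A$ defines a point. Any commutative $A$-algebra is again affine. Conversely, the right adjoint $x_*$ of a point is conservative, preserves colimits, and satisfies the projection formula. Hence $x$ arises from the affine algebra $x_*B$ (cf.\ \cite[\S5]{MNN}).

Regarded in $\C_B$, the object $x_*B$ is the kernel of $x^*$, and so it is compact. It follows that for a second point $y$ over $D$,
\begin{equation}\label{finitediag}
y^*x_*B=\Gamma(x_*B\otimes y_*D)\quad\text{is a perfect $B\otimes_KD$-module.}
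\end{equation}

We will often use the following form of Nakayama's lemma.

\begin{lemma}\label{flat}
Let $T\to R$ be a map of noetherian $k$-algebras with $T$ regular. Let $\mathfrak{q}\subset R$ be a prime lying over a maximal ideal $\mathfrak{n}\subset T$. Let $N$ be a perfect $K_R$-module such that $N\otimes_TT/\mathfrak{n}$ is even. Then $N_\mathfrak{q}$ is even, $\pi_0N_\mathfrak{q}$ is flat over $T$, and
\[(\pi_0N_\mathfrak{q})/\mathfrak{n}\simeq\pi_0(N_\mathfrak{q}\otimes_TT/\mathfrak{n}).\]
In particular, $N\otimes_TT/\mathfrak{n}=0$ implies $N_\mathfrak{q}=0$.
\end{lemma}
\begin{proof}
Choose regular parameters $s_1,\dots,s_r$ for $T_\mathfrak{n}$, and let $N_i$ be the iterated cofiber $N_\mathfrak{q}/(s_1,\dots,s_i)$. If $N_i$ is even, then $s_i$ is injective on $\pi_0N_{i-1}$ and surjective on $\pi_1N_{i-1}$. The latter module is finitely generated over $R_\mathfrak{q}$, so it vanishes. By descending induction, $N_\mathfrak{q}$ is even and the $s_i$ form a regular sequence on $\pi_0N_\mathfrak{q}$. The local criterion gives flatness.
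\end{proof}

\subsection{Affine covers}

Until the end of \S\ref{sec:ideals}, we assume that $\C$ is of finite type and Schur-finite. A family of algebras $A_i$ is \emph{conservative} if an object $M$ with $M\otimes A_i=0$ for all $i$ is zero. The next argument adapts the splitting construction of \cite[\S2]{Deligne}; compare \cite{Hyslop}.

\begin{proposition}\label{affinecover}
There is a finite conservative family of affine algebras in $\C$.
\end{proposition}
\begin{proof}
Let $P$ be a compact object whose categorical dimension $t$ is $0$ or $1$. Form the commutative algebra
\[D(P)=\sym(P\oplus P^\vee)/(\delta-1),\]
where $\delta$ is the coevaluation. After base change to $D(P)$, the unit splits off $P$. As an object, $D(P)$ has the summand $D_0=\varinjlim_n\sym^nP\otimes\sym^nP^\vee$. The map $\one\to D_0$ is the colimit of the coevaluations of the objects $\sym^nP$.

The partial trace of the symmetrizer of $P^{\otimes(n+1)}$ over the last factor is $(t+n)/(n+1)$ times the symmetrizer of $P^{\otimes n}$. Thus $\sym^nP$ is a retract of $\sym^{n+1}P\otimes P^\vee$ whenever $t+n\neq0$. Put $Q=\one$ if $t=1$, and $Q=P$ if $t=0$. For each $n\geq1$, the object $Q$ is a retract of some $\sym^nP\otimes Z$. The coevaluation of $\sym^nP$ therefore becomes a split injection after tensoring with $Q$. So for any $M$, the map $M\otimes Q\to M\otimes Q\otimes D_0$ is injective on homotopy classes of maps from compact objects. Hence $M\otimes D(P)=0$ implies $M\otimes Q=0$.

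Now suppose $t=0$. By the above, $D(P)$ and the finite localization of $\one$ away from $P$ form a conservative pair. Over $D(P)$ we have $P\simeq\one\oplus P'$ with $\dim\Sigma P'=1$, and the further algebra $D(\Sigma P')$ is conservative over $D(P)$. We obtain a conservative pair of algebras such that $P=0$ over the first, and
\[P\simeq\one\oplus\Sigma^{-1}\one\oplus P'',\qquad\dim P''=0,\]
over the second.

Start with $P=G\oplus\Sigma G$, and repeat this procedure with $P''$ over the second algebra. Suppose that a Schur functor of degree $n$ annihilates $P$. After $n$ steps, $\one^{\oplus n}$ is a summand of $P$ over the last algebra, so that algebra is zero. Over each of the other algebras, $P$ is a finite sum of shifts of the unit. These algebras are affine because $G$ generates $\C$.
\end{proof}

\subsection{A criterion for finite covers}

A point $y$ over $D$ \emph{lifts} to a commutative algebra $A\in\C$ if there is a map of $\einf$-$D$-algebras $y^*A\to D$. The next proof follows the pattern of Deligne's theorem that coherent topoi have enough points. Its elementary steps are those used in \cite{residue,BSY}.

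\begin{proposition}\label{criterion}
Let $\mathcal{U}$ be a set of commutative algebras in $\C$. Suppose that:
\begin{enumerate}
\item Every geometric point lifts to a member of $\mathcal{U}$.
\item If the colimit of a filtered system of points $(D_j,y_j)$ lifts to $A\in\mathcal{U}$, then so does some $y_j$.
\end{enumerate}
Then a finite subset of $\mathcal{U}$ is conservative.
\end{proposition}
\begin{proof}
The \emph{elementary covers} of an $\einf$-$K$-algebra $D$ are the following families:
\begin{itemize}
\item $\{D[a^{-1}],D/a\}$, for $a\in\pi_0D$;
\item $\{D\otimes_{\sym(\Sigma k)}k\}$, for a class in $\pi_1D$;
\item $\{D[z]/q(z)\}$, for a monic polynomial $q$ of positive degree.
\end{itemize}
Each is conservative on $D$-modules. For the second, this holds because $\sym(\Sigma k)$ is, as a module over itself, an extension of $k$ by $\Sigma k$.

Call a point over $D$ \emph{good} if there is a finite tree of elementary covers with root $D$, each leaf of which is zero or lifts to a member of $\mathcal{U}$. For a good point $y$, there are finitely many $A_i\in\mathcal{U}$ such that $y^*M=0$ whenever all $M\otimes A_i$ vanish. By Proposition \ref{affinecover}, it suffices to show that all points are good.

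Every elementary cover of a bad point has a bad member. A filtered colimit of bad points is bad, since by (2) a tree as above would descend to a finite stage. Starting from a bad point over $D$, we can therefore run transfinitely through the elementary covers of $D$, passing each time to a bad member. Repeat this countably many times.

The result is a bad point over a nonzero ring $D'$ for which $\pi_1D'=0$ and $L=\pi_0D'$ is an algebraically closed field. Since $L$ is ind-\'etale over a polynomial $k$-algebra, $D'\simeq K_L$ by \cite[\S7.5]{HA}. This contradicts (1).
\end{proof}

\section{Formal neighborhoods}

In this section we construct the completed local ring of $\C$ at a geometric point. After extending scalars, we may assume that $k$ is algebraically closed and that the point is defined over $K$. We write $t=(t_1,\dots,t_d)$.

\begin{proposition}\label{formal}
Let $x$ be a point over $K$, and put $E=x_*K$. For some $d\geq0$ there is a point $\widehat{x}$ over $K_{k[[t]]}$ which reduces to $x$ at $t=0$, and for which there is an equivalence of algebras
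\[\widehat{x}^*E\simeq\big(K_{k[[t]]}\otimes_{k[t]}k\big)^r,\qquad r\geq1.\]
\end{proposition}
\begin{proof}
Let $H^n=\Gamma(E^{\otimes(n+1)})$. Since $E$ is affine and $H^0=K$, we have $H^n\simeq(H^1)^{\otimes_Kn}$. By \eqref{finitediag}, $H^1$ is perfect over $K$. After setting $u=1$, the cosimplicial ring $\pi_*H^\bullet$ is therefore the cobar complex of a finite supergroup scheme $\mathcal{G}$. In characteristic zero, the functions on the identity component $\mathcal{G}^0$ form an exterior algebra on a space $V$ of odd primitive elements. Let $d=\dim V$, and let $r$ be the number of components of $\mathcal{G}$.

Let $H_0^n$ be the localization of $H^n$ at those elements of $\pi_0$ which the codegeneracy $H^n\to K$ sends to units. These form a cosimplicial $\einf$-ring whose homotopy is the cobar complex of $\mathcal{G}^0$. Put $R=\tot H_0^\bullet$. The spectral sequence of the totalization has
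\[E_2=\sym(V)[u^{\pm1}],\]
with $V$ in filtration one and in even total degree. It collapses, so $\pi_*R=k[[t]][u^{\pm1}]$ with the $(t)$-adic filtration. The classes $t_i$ give an $\einf$-map $K_{k[t]}\to R$, which on completion yields $K_{k[[t]]}\simeq R$.

Let $C^\bullet$ be the \v{C}ech nerve of $R\to K$. There is a natural map $C^\bullet\to H_0^\bullet$, and on totalizations it induces the identity of $R$. The Hopf algebra $\pi_*C^1$ is also exterior on $d$ odd primitives. In both spectral sequences, the primitives are identified with $(t)/(t)^2$. The map is thus an isomorphism on primitives, and $C^\bullet\simeq H_0^\bullet$.

Since $K$ is a dualizable $R$-algebra, $\tot\md(C^\bullet)$ is the $\infty$-category of $(t)$-complete $R$-modules \cite[\S2]{MNN}. We obtain a symmetric monoidal functor
\[\C\to\tot\md(H^\bullet)\to\tot\md(H_0^\bullet)\simeq\md(R)^\wedge_{(t)}\]
lifting $x^*$. It takes a compact object to a complete module whose reduction to $K$ is perfect. Such a module has finitely generated homotopy groups, by the complete Nakayama lemma applied one variable at a time. It is therefore perfect. Restricting to compact objects and taking Ind-completions gives $\widehat{x}$.

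Finally, $\widehat{x}^*E$ is the totalization of $H_0^\bullet\otimes_{H^\bullet}H^{\bullet+1}$. Its $E_2$-term is the cohomology of $\mathcal{G}^0$ acting by translation on the functions on $\mathcal{G}$. This is the algebra $k^r[u^{\pm1}]$, concentrated in filtration zero. So $\widehat{x}^*E$ is a product of $r$ algebras with homotopy $k[u^{\pm1}]$. Nullhomotopies of the $t_i$ identify each factor with $R\otimes_{k[t]}k$.
\end{proof}

\section{Construction of \'etale charts}

\subsection{Approximate points}

Let $S$ be a discrete $k$-algebra, and let $\E$ be a commutative algebra in the \emph{homotopy category} $\mathrm{Ho}(\C_S)$. Let $F=\Gamma(\E\otimes-)\colon\C\to\md(K_S)$ be the functor with kernel $\E$. The counit $\one\otimes_SF(M)\to\E\otimes M$ and the multiplication of $\E$ give a natural map
\begin{equation}\label{counit}
\E\otimes_SF(M)\to\E\otimes M,\qquad M\in\C.
\end{equation}

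\begin{definition}
We call $\E$ an \textbf{approximate point} over $S$ if $F$ preserves compact objects, the unit $K_S\to F(\one)$ is an equivalence, and \eqref{counit} is an equivalence for all $M$.
\end{definition}

Approximate points are stable under base change in $S$. By the projection formula, the kernel of a point over $K_S$ is an approximate point.

\begin{lemma}\label{spread}
If $S$ is a filtered colimit of algebras $S_j$, then every approximate point over $S$ is obtained by base change from one over some $S_j$.
\end{lemma}
\begin{proof}
Since $\C$ is of finite type, the functor $F\colon\C^\omega\to\mathrm{Perf}(K_S)$ descends to some $S_j$. The kernel of the descended functor is compact. We can then spread out the unit, the multiplication, and the axioms of a commutative algebra. Both sides of \eqref{counit} preserve colimits in $M$, so it is enough to test that map on $M=G$. The remaining conditions thus say that two maps between compact objects are equivalences, and they spread out too.
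\end{proof}

For approximate points $\E$ over $S$ and $\E'$ over $S'$, put
\[I(\E,\E')=\Gamma(\E\otimes\E').\]
This is a commutative algebra in the homotopy category of $K_{S\otimes_kS'}$-modules, and it is compatible with base change in each variable. It is perfect, being the image of the compact object $\E'$ under the $S'$-linear extension of $F$.

\begin{definition}
An approximate point $\E$ over $S$ is \textbf{unramified} if there is an idempotent $\epsilon\in\pi_0I(\E,\E)$ such that multiplication induces an equivalence $\epsilon I(\E,\E)\simeq K_S$.
\end{definition}

\subsection{Separable algebras}

A commutative algebra $A$ in $\mathrm{Ho}(\C)$ is \emph{separable} if its multiplication has a section as a map of bimodules. Equivalently, the multiplication $A\otimes A\to A$ is the projection onto a direct factor. We need the following result.

\begin{theorem}[Ramzi \cite{Ramzi}]\label{ramzi}
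Every separable commutative algebra in the homotopy category of a stable homotopy theory lifts to an $\einf$-algebra.
\end{theorem}

\begin{definition}
A \textbf{chart} is an affine, separable $\einf$-algebra $A\in\C$ such that $\pi_*\Gamma(A)=S[u^{\pm1}]$, with $S$ \'etale over some $k[t_1,\dots,t_d]$.
\end{definition}

For a chart we have $\Gamma(A)\simeq K_S$. Indeed, $k[t]$ is a free $\einf$-algebra, and \'etale algebras are determined by their homotopy groups \cite[\S7.5]{HA}.

\begin{proposition}\label{rigidify}
Let $\E$ be an unramified approximate point over an \'etale $k[t]$-algebra $S$. Then the underlying algebra $A\in\mathrm{Ho}(\C)$ of $\E$ lifts to a chart.
\end{proposition}
\begin{proof}
Put $I=I(\E,\E)=F(A)$. For $M=A$, the map \eqref{counit} is an isomorphism of algebras $\E\otimes_SI\simeq\E\otimes A$ in the homotopy category. It identifies the multiplication $\E\otimes A\to\E$ with the map induced by $I\to K_S$. The latter is the projection onto a direct factor, so $A$ is separable. By Theorem \ref{ramzi}, $A$ lifts to an $\einf$-algebra. We have $\pi_*\Gamma(A)=\pi_*F(\one)=S[u^{\pm1}]$.

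It remains to see that $A$ is affine. Let $M$ be an $A$-module with $\Gamma(M)=0$. For an $A$-module $N$ in $\mathrm{Ho}(\C)$, write $[N,M]^*_A$ for the graded group of $A$-linear maps in $\mathrm{Ho}(\C)$. Averaging with the separability idempotent makes this a retract of $[N,M]^*$, naturally in $N$. Hence $P\mapsto[\E\otimes_SP,M]_A^*$ is a cohomological functor on perfect $K_S$-modules. It vanishes on $K_S$, so it vanishes identically. Taking $P=F(G)$ and using \eqref{counit}, we find
\[[G,M]^*=[A\otimes G,M]_A^*=0.\]
Therefore $M=0$.
\end{proof}

\begin{lemma}\label{charts}
Let $A$ be a chart with $B=\Gamma(A)=K_S$.
\begin{enumerate}
\item If $y$ is a point over $K_L$ for a field $L$, then $y^*A$ is even and $\pi_0y^*A$ is finite \'etale over $L$.
\item If $y$ is a point over $K_T$ with $T$ smooth over $k$, then $y^*A$ is even, and $\pi_0y^*A$ is \'etale over $T$ and finite over $S\otimes_kT$.
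\item $A$ satisfies condition (2) of Proposition \ref{criterion}.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the K\"unneth formula shows that $\pi_*(y^*A)/(u-1)$ is a separable commutative superalgebra over $L$. It is thus finite-dimensional and semisimple. Its odd elements generate a nilpotent ideal, so they vanish. Part (2) follows from (1), \eqref{finitediag}, and Lemma \ref{flat} applied at every maximal ideal of $S\otimes_kT$.

For (3), let $(D,y)$ be the colimit of the $(D_j,y_j)$, and suppose given an algebra map $y^*A\to D$. By separability, there is an idempotent $\epsilon$ with $\epsilon\,y^*A\simeq D$. For large $j$ we can lift $\epsilon$ to an idempotent of $y_j^*A$. Since $B$ is a compact $\einf$-$K$-algebra, we can also lift the composite $B\to y^*A\to D$ to a map $B\to D_j$.

This map makes $D_j$ a $B\otimes_KD_j$-module, which is perfect because $S$ is smooth. The module $\epsilon\,y_j^*A$ is perfect by \eqref{finitediag}. These two modules become equivalent over $B\otimes_KD$, hence also after enlarging $j$. The $D_j$-algebra $\epsilon\,y_j^*A$ is then free of rank one, so its unit is an equivalence. This provides the lift.
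\end{proof}

\subsection{Existence of charts}

We use Artin approximation \cite[Th.~1.10]{Artin} in the following form. Let $L$ be a field and $S_0\subset L[[t]]$ a finitely generated $L[t]$-subalgebra. Then there is an \'etale $L[t]$-algebra $S$ with $S/(t)=L$, and an $L[t]$-algebra map $S_0\to S$ which agrees with the inclusion modulo $(t)$.

\begin{proposition}\label{existence}
Every geometric point of $\C$ lifts to a chart.
\end{proposition}
\begin{proof}
Let $y$ be a geometric point over $K_L$, with kernel $E\in\C_L$.

\emph{Step 1: approximation.} In this step and the next we work with $\C_L$ over the ground field $L$. Proposition \ref{formal} gives a point over $K_{L[[t]]}$. By Lemma \ref{spread}, its kernel descends to an approximate point $\E_0$ over a finitely generated $L[t]$-subalgebra $S_0\subset L[[t]]$. After enlarging $S_0$, we may assume that
\[I(\E_0,E)\simeq\big(K_{S_0}\otimes_{L[t]}L\big)^r\]
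as algebras in the homotopy category, since both sides are perfect. Choose $S_0\to S$ by Artin approximation, and put $\E=\E_0\otimes_{S_0}S$. We then have isomorphisms of algebras
\begin{equation}\label{fiber}
\E\otimes_SS/(t)\simeq E,\qquad I(\E,E)\simeq K_L^r.
\end{equation}

\emph{Step 2: $\E$ is unramified near the origin.} Let $I=I(\E,\E)$, a perfect module over $K_{S\otimes_LS}$. By \eqref{fiber}, its fiber over the origin of the second factor is $K_L^r$. Lemma \ref{flat} shows that $I$ is even at $(0,0)\in\spec(S\otimes_LS)$. It also shows that $\pi_0I$ is \'etale over the second factor at every point above $(0,0)$. Since $\pi_0I$ and $\pi_1I$ are finite over $S\otimes_LS$, both statements hold over an open neighborhood $W$ of $(0,0)$.

Shrink $\spec S$ around the origin so that the diagonal lies in $W$. The multiplication map defines a closed immersion $\spec S\to\spec\pi_0I$. This is a section of the second projection, and it lands in the \'etale locus. It is therefore also an open immersion, and $\pi_1I$ vanishes on its image. So $\E$ is unramified over $L$.

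\emph{Step 3: specialization to $k$.} The field $L$ is the filtered union of its smooth $k$-subalgebras $T$. For large $T$, the pair $(S,\E)$ comes from an \'etale $T[t]$-algebra $S_T$ and an approximate point $\E_T$ over $S_T$. Enlarging $T$, we may assume that an idempotent of $\Gamma(\E_T\otimes_T\E_T)$ cuts out $K_{S_T}$, as both modules are perfect over $K_{S_T\otimes_TS_T}$.

For each closed point $\tau\in\spec T$, the fiber $\E_\tau$ is then unramified over $k(\tau)$. It is unramified over $k$ too, because $k(\tau)/k$ is separable. Proposition \ref{rigidify} turns it into a chart $A_\tau$.

Consider $N=y^*\E_T$, a perfect module over $K_{S_T\otimes_kL}$. Its fiber at the tautological point $T\otimes_kL\to L$ is $K_L^r$, by \eqref{fiber}. By Lemma \ref{flat}, there is a prime at which $\pi_0N$ is nonzero and flat over $T\otimes_kL$. The image of the support of $\pi_0N$ in $\spec(T\otimes_kL)$ is thus a constructible set containing a generic point, and so it contains a nonempty open set. This open set meets the fiber over some closed point $\tau\in\spec T$.

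By the last assertion of Lemma \ref{flat}, $y^*A_\tau=N\otimes_Tk(\tau)$ is nonzero. By Lemma \ref{charts}(1), it is a product of copies of $K_L$. Hence $y$ lifts to $A_\tau$.
\end{proof}

\section{Proof of the recognition theorem}

\subsection{Descent}

Recall that a commutative algebra $A$ is \emph{descendable} if $\one$ lies in the thick $\otimes$-ideal generated by $A$. In this case $\C\simeq\tot\md_\C(A^{\otimes(\bullet+1)})$ by \cite[\S3]{galois}.

\begin{construction}\label{stack}
By Propositions \ref{criterion} and \ref{existence} and Lemma \ref{charts}(3), there is a finite conservative family of charts. Let $A$ be its product, and let $x$ be the corresponding point over $B=\Gamma(A)=K_S$. Put $B^n=\Gamma(A^{\otimes(n+1)})$, so that $B^n\simeq B^1\otimes_B\dots\otimes_BB^1$.

By Lemma \ref{charts}(2), $B^1$ is even, both maps $B\to B^1$ are \'etale, and $\pi_0B^1$ is finite over $S\otimes_kS$. Thus $\spec\pi_0B^\bullet$ is an \'etale groupoid. Its quotient $X$ is a smooth Deligne--Mumford stack of finite type with finite diagonal. The structure sheaves of the $B^n$ descend to a sheaf $\otop$ on $X$. This defines $\X$, and
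\[\qc(\X)\simeq\tot\md(B^\bullet)\simeq\tot\md_\C(A^{\otimes(\bullet+1)}).\]
\end{construction}

\begin{proof}[Proof of Theorem \ref{mainB}]
We must show that $A$ is descendable. Let $J$ be the fiber of $\one\to A$. Then $\Sigma x^*J$ is a summand of $x^*A=B^1$. Consequently $x^*\sym^nJ$ is a summand of a shift of $\Lambda^n_BB^1$.

The $S$-module $\Lambda^n_S\pi_0B^1$ is flat. For large $n$ it vanishes at the generic points of $\spec S$, and so it is zero. Since $A$ is conservative, $\sym^nJ=0$ for such $n$.

On the other hand, $\sym^nJ$ has a finite filtration with graded pieces $\Sigma^{-i}\Lambda^iA$ for $0\leq i\leq n$. The piece with $i=0$ is $\one$, and the others lie in the thick $\otimes$-ideal generated by $A$. Hence $\one$ lies in that ideal.
\end{proof}

The stack $\X$ does not depend on the choice of charts. Indeed, descendability gives $y^*A\neq0$ for every geometric point $y$. Adding further charts to the family therefore only enlarges the atlas.

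\subsection{Thick and localizing ideals}\label{sec:ideals}

Since $X$ is smooth, an object of $\C\simeq\qc(\X)$ is compact exactly when its homotopy sheaves are coherent. For a prime $\mathfrak{p}\subset S$, put $E_\mathfrak{p}=x_*K_{\kappa(\mathfrak{p})}$. The \emph{support} of $M\in\C$ is the image in $|X|$ of the set of $\mathfrak{p}$ with $M\otimes E_\mathfrak{p}\neq0$. For compact $M$, this is the support of the homotopy sheaves.

\begin{theorem}\label{ideals}
Support gives a bijection between localizing $\otimes$-ideals of $\C$ and subsets of $|X|$. The natural map $\phi\colon|X|\to\mathrm{Spc}(\C^\omega)$ is a homeomorphism. In particular, every closed subset of $|X|$ is the support of a compact object.
\end{theorem}
\begin{proof}
The residue fields of $S$ generate its derived category \cite{Neeman}. By descendability, the $E_\mathfrak{p}$ generate $\C$ as a localizing ideal. Each $M\otimes E_\mathfrak{p}$ is a sum of shifts of $E_\mathfrak{p}$. So $M$ generates the same localizing ideal as those $E_\mathfrak{p}$ for which $M\otimes E_\mathfrak{p}\neq0$. Finally,
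\[\Gamma(E_\mathfrak{p}\otimes E_\mathfrak{q})=K_{\kappa(\mathfrak{p})}\otimes_BB^1\otimes_BK_{\kappa(\mathfrak{q})}\]
is nonzero exactly when $\mathfrak{p}$ and $\mathfrak{q}$ have the same image in $|X|$. This proves the first claim.

The map $\phi$ sends $z$ to the ideal of compact objects vanishing at $z$. It is continuous, and it is spectral because $|X|$ is noetherian. Fix a prime $\mathcal{P}\subset\C^\omega$, and let $W$ be the set of points at which all objects of $\mathcal{P}$ vanish. This set is closed under generization. It is nonempty, since otherwise $\mathcal{P}$ would contain an object supported at every generic point, and such an object generates $\C$ as an ideal. Let $\C_\mathcal{P}$ be the finite localization away from $\mathcal{P}$. In $\C_\mathcal{P}$, a tensor product of nonzero compact objects is nonzero.

Let $z$ be a closed point of $W$. Choose $\mathfrak{p}$ above $z$, and put $Q_z=x_*K_{S/\mathfrak{p}}$. The map $\spec S/\mathfrak{p}\to\overline{\{z\}}$ is finite over a neighborhood of $z$. The homotopy sheaves of $Q_z$ are therefore coherent outside a closed subset of $\overline{\{z\}}\setminus\{z\}$. That subset is disjoint from $W$, so it is contained in the support of an object of $\mathcal{P}$. It follows that $Q_z$ becomes a compact object of $\C_\mathcal{P}$, with support $\{z\}$.

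Two distinct closed points of $W$ would now give nonzero compact objects with zero tensor product. So $W$ consists of the generizations of a single point $z$. If $P\notin\mathcal{P}$, then $P\otimes Q_z\neq0$ in $\C_\mathcal{P}$, which shows that $\phi(z)=\mathcal{P}$. If also $\phi(z')=\mathcal{P}$, then no nonzero compact object of $\C_\mathcal{P}$ vanishes at $z'$. Applying this to $Q_z$ gives $z'=z$. Thus $\phi$ is a spectral bijection which reflects specializations, and so it is a homeomorphism.
\end{proof}

\subsection{Properness}

\begin{proof}[Proof of Theorem \ref{mainA}]
Let $\C$ be rigid, smooth and proper. By Lemma \ref{smoothproper} and Theorem \ref{mainB}, we have $\C\simeq\qc(\X)$. Suppose that $X$ is not proper. Then its coarse space contains a closed affine curve $C$, as one sees by taking a curve through a boundary point of a compactification.

By Theorem \ref{ideals}, there is a compact object $P$ whose support is the preimage of $C$. The homotopy sheaves of $P\otimes P^\vee$ are coherent and have no higher cohomology. Hence
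\[\pi_0\mathrm{End}(P)=H^0\big(X,\pi_0(P\otimes P^\vee)\big).\]
The pushforward of this sheaf to the coarse space is coherent, and its unit section has support $C$. The space of sections is therefore infinite-dimensional, contradicting the properness of $\C$.

Conversely, let $\X$ be smooth and proper. Then $\qc(\X)$ consists of the modules over an algebra on the connective derived stack $(X,\tau_{\geq0}\otop)$. Quasi-coherent sheaves on a quasi-compact, separated derived Deligne--Mumford stack in characteristic zero are compactly generated \cite{HR}, so the same holds for $\qc(\X)$. The unit is compact because $X$ has finite cohomological dimension. Compact objects restrict to compact objects on affine \'etale covers. Thus $\qc(\X)$ is rigid.

It is proper by the finiteness of coherent cohomology. Its diagonal bimodule is the structure sheaf of the diagonal in
\[\qc(\X)\otimes_K\qc(\X)\simeq\qc(\X\times_K\X).\]
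This has coherent homotopy sheaves on a smooth stack, so it is compact. Finally, an affine \'etale cover of $X$ by schemes with \'etale coordinates gives a conservative family of charts. Construction \ref{stack} therefore recovers $\X$.
\end{proof}

\section{Applications}

\subsection{Picard groups}

We use descent for Picard spectra, as in \cite{MS,torus}.

\begin{theorem}\label{picard}
Suppose $k$ is algebraically closed. Let $\C$ be rigid, smooth and proper over $K$, and suppose that the associated stack $X$ is connected. There is an exact sequence
\[0\to V_0\to\pic(\C)\to\mathbb{Z}/2\times\pic(X)\to V_{-1}.\]
Here $V_i$ is a $\mathbb{Q}$-vector space with a finite filtration by subquotients of the groups $H^{2j+1-i}(X,\OO_X)$, $j\geq1$. In particular, the middle map is an isomorphism on torsion subgroups. It is an isomorphism if $H^s(X,\OO_X)=0$ for $s\geq3$.
\end{theorem}
\begin{proof}
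Consider the \'etale sheaf $\mathfrak{pic}$ of Picard spectra of $\otop$. Since $X$ is regular, $\pi_0\mathfrak{pic}=\mathbb{Z}/2$ by \cite[\S2.4]{MS}, and this factor of $\pic(\C)$ is split off by $\Sigma\one$. We have $\pi_1\mathfrak{pic}=\OO_X^\times$. The remaining homotopy sheaves are copies of $\OO_X$ in degrees $3,5,\dots$.

Put $V_i=\pi_i\Gamma(X,\tau_{\geq2}\mathfrak{pic})$, and take the long exact sequence of
\[\tau_{\geq2}\mathfrak{pic}\to\tau_{\geq1}\mathfrak{pic}\to\Sigma\OO_X^\times.\]
The boundary map $H^0(X,\OO_X^\times)=k^\times\to V_0$ vanishes, because scalars act on $\one$. The filtration on $V_i$ comes from the descent spectral sequence.
\end{proof}

\subsection{Comparison with ordinary stacks}

We now remove the periodicity assumption.

\begin{proposition}\label{graded}
Let $\mathcal{D}$ be a Schur-finite rigid stable homotopy theory of finite type over $k$. Let $X$ be the stack associated with $\C=\mathcal{D}\otimes_kK$. Then $\gm$ acts on $X$, and $\mathcal{D}\simeq\qc(Y,\otop)$ for a sheaf of $\einf$-$k$-algebras on the smooth site of $Y=[X/\gm]$. The odd homotopy sheaves vanish, and $\pi_{2j}\otop=\omega^{\otimes j}$ for a line bundle $\omega$ with associated $\gm$-torsor $X\to Y$.
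\end{proposition}
\begin{proof}
The algebra $A$ of Construction \ref{stack} is affine in $\mathcal{D}$. It is descendable there, since $k\to K$ splits as a map of modules. The ring $\Gamma(A\otimes A)$, now formed in $\mathcal{D}$, is the pullback of $A$ along a point of $\C$ over $B\otimes_kK\simeq K_{S[v^{\pm1}]}$. Here $v$ is the ratio of the two periodicity classes.

By Lemma \ref{charts}(2), this ring is even and \'etale over $S[v^{\pm1}]$. The \v{C}ech nerve of $A$ in $\mathcal{D}$ thus gives a smooth groupoid, and by descent $\mathcal{D}\simeq\qc(Y,\otop)$ for its quotient $Y$.

The cocycle $v$ defines $\omega=\pi_2\otop$, and the subgroupoid $\{v=1\}$ presents $X$. So $X$ is an open substack of the torsor associated with $\omega$. It is the whole torsor, because a geometric point of the torsor defines a geometric point of $\C$, which lifts to $A$.
\end{proof}

\begin{lemma}\label{retract}
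Let $(Z,\otop)$ be either $\X$ or the derived stack of Proposition \ref{graded}. Suppose that $\mathrm{Ext}^{2j+1}_Z(L_{Z/k},\pi_{2j}\otop)=0$ for all $j\geq1$. Then $\qc(Z,\otop)$ is the $\infty$-category of modules over a commutative algebra $\mathcal{R}\in\qc(Z)$ with $\pi_*\mathcal{R}=\pi_*\otop$.
\end{lemma}
\begin{proof}
Let $Z'=(Z,\tau_{\geq0}\otop)$. Its Postnikov stages are successive square-zero extensions of $Z$ by the sheaves $\Sigma^{2j}\pi_{2j}\otop$. The obstructions to extending the identity of $Z$ over these stages lie in the given Ext groups. We therefore get a morphism $r\colon Z'\to Z$, which is affine because it is so on truncations. Take $\mathcal{R}=r_*\otop$.
\end{proof}

\begin{corollary}
In Theorem \ref{mainB}, suppose that $H^{2j+1}(X,T_X)=0$ for all $j\geq1$, as is the case when $\dim X\leq2$. Then $\C\simeq\qc(X)\otimes_kK$ as stable homotopy theories.
\end{corollary}
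\begin{proof}
The algebra map $\OO_X\otimes_kK\to\mathcal{R}$ is an isomorphism on homotopy sheaves.
\end{proof}

\begin{proposition}\label{trivialaction}
In Proposition \ref{graded}, suppose that $k$ is algebraically closed and that $\gm$ acts trivially on the coarse space of $X$. Then $\mathcal{D}\simeq\qc(X)$ as $k$-linear $\infty$-categories.
\end{proposition}
\begin{proof}
We may assume that $X$ is connected. Let $\mathcal{I}$ be the inertia of $Y$, pulled back to $X$. The map $\mathcal{I}\to X\times\gm$ is a base change of the diagonal of $X$, so it is finite and unramified. By hypothesis it is surjective.

Let $\mathcal{I}^0$ be the reduced closure of the identity component of the generic stabilizer. It is integral, and it is finite, unramified and dominant over the normal stack $X\times\gm$. Hence it is a connected finite \'etale cover of that stack. It has a section over $X\times\{1\}$. By the K\"unneth formula for fundamental groups, it is pulled back from the degree $m$ cover of $\gm$, for some $m\geq1$. Generically it is a central subgroup, and so it is one everywhere.

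We thus obtain a central $\gm$ in the inertia of $Y$, which acts on $\omega$ with weight $\pm m$. This gives a weight decomposition $\qc(Y)=\prod_w\qc(Y)_w$, in which $L_{Y/k}$ has weight zero. The Ext groups of Lemma \ref{retract} therefore vanish.

The weight pieces of the resulting algebra $\mathcal{R}$ are the $\Sigma^{2j}\omega^{\otimes j}$, and the multiplication maps between them are equivalences. Consequently
\[\mathcal{D}\simeq\prod_{0\leq w<m}\qc(Y)_w.\]
The same description applies to the modules over $\bigoplus_j\omega^{\otimes j}$, and these form $\qc(X)$.
\end{proof}

\subsection{Calabi--Yau categories}

\begin{proof}[Proof of Theorem \ref{mainCY}]
It is clear that (2) implies (1). Assume (1), and apply Proposition \ref{graded} to $\mathcal{D}=\mathrm{Ind}(\mathcal{A})$. The stack $X$ is smooth and proper. We may assume that it is connected, of dimension $d$.

The inverse of the Serre functor has kernel $\Delta^\vee$, so $\Delta^\vee$ is a shift of $\Delta$. On $\X\times_K\X$, the nonzero homotopy sheaves of $\Delta$ are $\delta_*\OO_X$, where $\delta$ is the diagonal. By duality for the finite map $\delta$, those of $\Delta^\vee$ are $\delta_*(\Omega_X^d)^{-1}$. Pushing forward along a projection, we conclude that $\Omega_X^d$ is trivial.

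A trivializing section is an eigenvector for $\gm$. The sum of the tangent weights is therefore the same at all fixed points. Suppose that the action on the coarse space were nontrivial. The Bia{\l}ynicki-Birula decomposition \cite[\S5]{AHR} would give one fixed point whose tangent weights are nonnegative and not all zero, and another whose tangent weights are nonpositive. This is impossible, so Proposition \ref{trivialaction} applies.
\end{proof}

\begin{example}
Let $\mathcal{A}$ be the K3 category of a very general complex cubic fourfold. Its Serre functor is $[2]$, and the Euler form on its numerical Grothendieck group is definite \cite{AT}. If $\mathcal{A}\simeq\mathrm{Perf}(X)$, then $X$ has positive dimension. The pushforward $P$ of the structure sheaf of a $\mathbb{C}$-point would then satisfy $\chi(P,P)=0$ and $\chi(\OO_X,P)=1$, contradicting definiteness. Hence $\mathcal{A}$ has no $\mathbb{C}$-linear symmetric monoidal structure in which all objects are dualizable.
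\end{example}

\end{document}
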